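# Quasiconformal distortion of Hausdorff measures: all gauges, an absolute constant, and rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp distortion under planar $K$-quasiconformal maps of every Hausdorff measure that is not a multiple of area. The constant depends neither on $K$ nor on the gauge. For power gauges, we strengthen Tolsa's inequality from weak to strong type and replace its constant by an absolute one. We also prove that no Ahlfors regular set of dimension $s\in(0,2)$ attains Astala's upper dimension bound, and that the critical measure of the image vanishes for sets of finite measure and positive lower density.

## 1. Introduction

Throughout, $K>1$, the map $\phi:\mathbb C\to\mathbb C$ is $K$-quasiconformal, $d(U)$ is the diameter of $U$, and $B(x,r)$ is a closed disk. Put $\kappa=1-1/K$. For $0<s<2$ put
$$
t=\frac{2Ks}{2+(K-1)s},\qquad p=\frac{2}{t\kappa},\qquad\text{so that}\quad 1-\frac1p=\frac{t}{Ks}.
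$$

### Known results

Astala [2] proved that $\dim_H E\le s$ implies $\dim_H\phi(E)\le t$. Lacey, Sawyer and Uriarte-Tuero [13], extending [3], proved that $H^s(E)=0$ implies $H^t(\phi E)=0$. Tolsa [21] proved, in an equivalent form, that for a compact subset $E$ of a disk $X$,
$$
\frac{H^t(\phi E)}{d(\phi X)^t}\le C\left(\frac{H^s(E)}{d(X)^s}\right)^{t/(Ks)}. \tag{1}
$$
In his proof $C$ depends on $K$ and on the dimension. The result was published by Astala, Clop, Tolsa, Uriarte-Tuero and Verdera [4, Theorem 1.2], and to my knowledge it is still the best general estimate. Uriarte-Tuero [22] constructed extremal examples for powers and for certain gauges close to powers.

The paper [4] also treats contents with more general gauges $h$. It requires $\int_r^\infty h(\rho)\rho^{-3}d\rho\lesssim h(r)/r^2$, which, as noted there, excludes $r^2\log(1/r)$. Strict improvements of Astala's dimension bounds are known for subsets of lines and for rectifiable sets [3, 16, 19]. The recent proof of Iwaniec's conjecture [1] gives a new route to Astala's theorem; we do not use it.

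### New results

A *gauge* is a continuous nondecreasing function $h:[0,\infty)\to[0,\infty)$ with $h(0)=0$ such that $h(r)/r^2$ is nonincreasing and tends to $\infty$ as $r\to0$. The measure $H^h$ is defined by the sums $\sum h(d(U_i))$.

This class loses no generality. Let $h$ be continuous and increasing with $h(0)=0$. If $\liminf_{r\to0}h(r)/r^2<\infty$, then $H^h$ is a multiple of area. Otherwise $\tilde h(r)=\inf_{0<c\le1}c^{-2}h(cr)$ is a gauge, and subdividing covers shows that $H^{\tilde h}\approx H^h$.

Given a gauge $h$, define $h_K$ by
$$
h_K(\varrho(r))=h(r),\qquad \varrho(r)=r^{1/K}h(r)^{\kappa/2}.
$$
It is again a gauge, because
$$
\frac{h_K(\varrho(r))}{\varrho(r)^2}=\left(\frac{h(r)}{r^2}\right)^{1/K}. \tag{2}
$$
If $h(r)=r^s$, then $h_K(r)=r^t$. If $h(r)=r^2\log^a(1/r)$ near $0$, with $a>0$, then $h_K(r)\approx r^2\log^{a/K}(1/r)$.

**Theorem 1.** *There is an absolute constant $A\ge1$ with the following property. Let $X$ be compact with $d(X)=d(\phi X)=1$. Let $h$ be a gauge, and let $E\subset X$ be Borel with $H^h(E)<\infty$. Then there is a function $J\ge0$ such that*
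$$
H^{h_K}(\phi F)=\int_F J\,dH^h\qquad\text{for all Borel }F\subset E,
$$
*and the following hold.*

*(a) $\displaystyle\int_{\{J>1\}}J^{K/(K-1)}\,dH^h\le A$. In particular,*
$$
H^{h_K}(\phi E)\le H^h(E)+A^{\kappa}H^h(E)^{1/K}. \tag{3}
$$

*(b) If $h(r)=r^s$ with $0<s<2$, then $\displaystyle\int_E J^p\,dH^s\le A$.*

By (b), Hölder's inequality and scaling, **(1) holds for every compact set $X\supset E$ of positive diameter, with**
$$
C=A^{\frac t2\left(1-\frac1K\right)}\le A .
$$
This constant is bounded uniformly in $K$ and $s$, and tends to $1$ as $K\to1$.

Inequality (1), applied to all subsets of $E$, says that $J\in L^{p,\infty}$. Part (b) is the corresponding strong-type estimate. A version of (b) with a constant depending on $K$ and $s$ can probably be extracted from the content estimates of [4], although I have not seen it stated. The integral bound in (a) is false for area, as $z|z|^{1/K-1}$ shows.

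Theorem 1 is sharp.

**Theorem 2.** *(a) For every $K>1$ and every gauge $h$ there are a $K$-quasiconformal $\phi$ and a compact $E$ with $H^h(E)\le4h(1)$ and $H^{h_K}(\phi E)\ge h(1)/180$. Hence $h_K$ cannot be replaced by any gauge $g$ with $g(r)/h_K(r)\to\infty$ as $r\to0$.*

*(b) Fix $K$ and $s$, and let $\Phi\ge0$ be Borel with $\Phi(y)/y^p\to\infty$ as $y\to\infty$. Then $\int_E\Phi(J)\,dH^s=\infty$ for some $\phi,X,E$ as in Theorem 1(b).*

For large classes of sets, however, the left side of (1) is zero. A compact set $E$ with $d(E)>0$ is *$(s,\Lambda)$-regular* if it is the support of a measure $m$ with
$$
\Lambda^{-1}r^s\le m(B(x,r))\le\Lambda r^s\qquad(x\in E,\ 0<r\le d(E)).
$$

**Theorem 3.** *Let $0<s<2$ and $K>1$.*

*(a) There is $t_0=t_0(s,K,\Lambda)<t$ such that $\dim_H\phi(E)\le t_0$ for every $(s,\Lambda)$-regular set $E$.*

*(b) Let $E$ be Borel with $H^s(E)<\infty$. If $\liminf_{r\to0}r^{-s}H^s(E\cap B(x,r))>0$ for $H^s$-a.e. $x\in E$, then $H^t(\phi E)=0$.*

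Part (a) covers all self-similar sets of dimension $s$ with the open set condition. Part (b) covers all Borel sets of finite $s$-dimensional packing measure, by [14, Theorems 5.12 and 6.11].

### Method and conventions

The main step is the quasi-invariance of an entropy defined by a maximal function (Proposition 7). We factor $\phi$ into nearly conformal maps, following Gehring and Reich [9]. The use of entropy comes from [2, 7].

The linear estimate uses partial balayage together with an $L^2$ isometry. Ouyang, Spector and Stockdale [17] used this combination for weak-type bounds. We integrate over the balayage level, as is done for Burkholder's functions in [6], and keep a remainder term. That term yields Theorem 3.

We use the standard theory of quasiconformal maps [5]: compactness, quasisymmetry, holomorphic dependence on the Beltrami coefficient, and the factorization of a $K_1K_2$-quasiconformal map into a $K_1$- and a $K_2$-quasiconformal map.

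Let $\mathcal C$ be the Cauchy transform and $S=\partial\mathcal C$ the Beurling transform. Recall that $S$ is an $L^2$ isometry and that $\int fSg=\int gSf$. We write $\langle f\rangle_B$ for the mean of $f$ over $B$, and $M$ for the centered Hardy–Littlewood maximal operator. Put $Q=B(0,10)$. In Sections 2–4, $C$ denotes absolute constants.

## 2. An inequality for the Beurling transform

**Lemma 4.** *Let $f\ge0$ be bounded and compactly supported, with $\int f=1$. There is a Borel function $G$ with*
$$
\max(1,\tfrac13Mf)\le G\le\max(1,36Mf) \tag{4}
$$
*such that*
$$
\int_Q|Sf|+\frac12\int_Q\frac{(|Sf|-G)^2}{G}\le\int f\log G+C. \tag{5}
$$

*Proof.* Fix an open disk $O$ containing the closed $1$-neighborhood of $\operatorname{supp}f$. For $\theta\ge1$, let $v_\theta$ minimize
$$
\int_O\tfrac12|\nabla v|^2+(\theta-f)v
$$
over nonnegative $v\in H^1_0(O)$. By the standard theory of the obstacle problem [12, Chapters II and IV]:

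- $v_\theta\in W^{2,q}(O)$ for all $q<\infty$;
- $f_\theta:=f+\Delta v_\theta\le\theta$, with equality a.e. on $\Omega_\theta:=\{v_\theta>0\}$;
- $v_\theta\le w$ for every nonnegative $w\in H^1(O)$ with $f+\Delta w\le\theta$.

In particular, $\Omega_\theta$ decreases as $\theta$ increases. Define
$$
G(z)=\sup\big(\{1\}\cup\{\theta\ge1:z\in\Omega_\theta\}\big).
$$

*Upper bound in (4).* Given radii $\rho(y)$, put
$$
g=\int\frac{1_{B(y,\rho(y))}}{\pi\rho(y)^2}f(y)\,dy,\qquad w=\frac1{2\pi}\log|\cdot|*(g-f).
$$
Suppose that $g\le\theta$. By the mean value property, $w\ge0$, and $w$ vanishes at any point which lies outside $B(y,\rho(y))$ for a.e. $y\in\operatorname{supp}f$. Since $f+\Delta w=g$, we have $v_\theta\le w$.

The choice $\rho\equiv1$ gives $g\le1/\pi$, so $v_\theta$ has compact support in $O$. Extend it by zero to $\mathbb C$.

Next fix $x$ and choose $\rho(y)=|y-x|/2$. If $z\in B(y,\rho(y))$, then $\frac23|z-x|\le|y-x|\le2|z-x|$. Hence
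$$
g(z)\le\frac{9}{\pi|z-x|^2}\int_{B(x,2|z-x|)}f\le36Mf(x).
$$
Thus $v_\theta(x)=0$ whenever $\theta\ge\max(1,36Mf(x))$.

*Lower bound in (4).* Since $v_\theta\ge0$ and $-\Delta v_\theta\ge f-\theta$, Green's formula gives
$$
v_\theta(x)\ge\frac1{2\pi}\int_{B(x,2r)}\log\frac{2r}{|y-x|}\,(f(y)-\theta)\,dy
\ge r^2\Big(\frac{\log2}2\langle f\rangle_{B(x,r)}-\theta\Big).
$$
As $\frac12\log2>\frac13$, this proves (4).

*Proof of (5).* We have $D^2v_\theta=0$ a.e. off $\Omega_\theta$, and $S\Delta v_\theta=4\partial^2v_\theta$. So $f_\theta=f$ and $Sf_\theta=Sf$ a.e. off $\Omega_\theta$. From $\int f_\theta=\int f$ we get $\theta|\Omega_\theta|=\int_{\Omega_\theta}f$. Therefore
$$
L:=\int(G-1)=\int_1^\infty|\Omega_\theta|\,d\theta=\int f\log G .
$$
Since $S$ is an isometry,
$$
\int_{\mathbb C\setminus\Omega_\theta}|Sf|^2\le\|f_\theta\|_2^2=\theta^2|\Omega_\theta|+\int_{\mathbb C\setminus\Omega_\theta}f^2 .
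$$
Integrate against $d\theta/\theta^2$ over $(1,\infty)$. Using $f\le3G$ a.e., we obtain
$$
\int\frac{|Sf|^2}G\le L+\int\frac{f^2}G\le L+3 .
$$
Also $\int_QG\le L+|Q|$. Add these two bounds and use
$$
\frac{|Sf|^2}G+G=2|Sf|+\frac{(|Sf|-G)^2}G .\qquad\square
$$

The coefficient $1$ in front of $\int f\log G$ is what produces the sharp exponents below.

**Lemma 5.** *Let $m$ be a probability measure on a compact set $Y$. Let $r:Y\to[r_0,1]$, with $r_0>0$, and $\Theta:Y\to[1,\infty)$ be Borel functions such that*
$$
m(B(x,\rho))\le\Theta(x)\rho^2\qquad\text{for all }\rho\ge r(x).
$$
*Put $B_x=B(x,r(x))$. If $|\nu|\le1_Q$, then*
$$
\Big|\int\langle S\nu\rangle_{B_x}\,dm(x)\Big|\le\int\log\Theta\,dm+C.
$$

*Proof.* Apply Lemma 4 to $f=\int|B_y|^{-1}1_{B_y}\,dm(y)$. The left side equals $|\int\nu Sf|$, so it is at most
$$
\int f\log G+C=\int\langle\log G\rangle_{B_x}\,dm(x)+C .
$$
Define
$$
N(x)=\int\frac{1_{4B_y}(x)}{m(4B_y)}\,dm(y),\qquad\text{so that}\quad\int N\,dm=1.
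$$
Fix $x$, and write $f=f_1+f_2+f_3$ according to the following three ranges of $y$.

1. $|y-x|>4\max(r(x),r(y))$. If $z\in B_x$ and $B_y$ meets $B(z,\rho)$, then $4r(x)<|y-x|<2\rho$. Hence $Mf_1\le C\Theta(x)$ on $B_x$.

2. $r(y)\ge r(x)$ and $|y-x|\le4r(y)$. Here $x\in4B_y$ and $m(4B_y)\le64\,\Theta(x)r(y)^2$. Hence $\|f_2\|_\infty\le C\Theta(x)N(x)$.

3. $r(y)<r(x)$ and $|y-x|\le4r(x)$. Here $\|f_3\|_1\le16\,\Theta(x)r(x)^2$. The weak $(1,1)$ inequality gives $\langle(Mf_3)^{1/2}\rangle_{B_x}\le C\Theta(x)^{1/2}$.

By Jensen's inequality and (4),
$$
\langle\log G\rangle_{B_x}\le2\log\langle G^{1/2}\rangle_{B_x}\le\log\Theta(x)+\log(1+N(x))+C.
$$
Integrate, using $\log(1+N)\le N$. $\square$

## 3. A quasi-invariant entropy

An $e^\varepsilon$-quasiconformal map has Beltrami coefficient $\frac\varepsilon2\nu$ with $|\nu|\le1$, since $\tanh(\varepsilon/2)\le\varepsilon/2$.

**Lemma 6.** *For each $r_0>0$ there is $\varepsilon_0>0$ with the following property. Let $\psi:\mathbb C\to\mathbb C$ be quasiconformal with coefficient $\frac\varepsilon2\nu$, where $|\nu|\le1$ and $0<\varepsilon\le\varepsilon_0$. Let $B\subset B(0,5)$ be a disk of radius $r\ge r_0$. If $U\subset B$, $d(U)\ge r$, $Y\subset B(0,5)$ and $d(Y)\ge1$, then*
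$$
\left|\log\frac{d(\psi U)/d(U)}{d(\psi Y)/d(Y)}-\frac\varepsilon2\operatorname{Re}\langle S(\nu1_Q)\rangle_B\right|\le C\varepsilon ,
$$
*where $C$ is absolute.*

*Proof.* All implied constants in this proof are absolute. We may assume that $\psi$ fixes $0$ and $1$. Let $\psi_\lambda$ be the map with this normalization and coefficient $\lambda\nu$. It depends holomorphically on $\lambda$, and $|\psi_\lambda|\le C$ on $Q$ for $|\lambda|\le1/2$. By Cauchy's estimates,
$$
\psi(z)=z+\tfrac\varepsilon2V(z)+O(\varepsilon^2)\quad\text{on }Q,\qquad |V|\le C,\qquad\bar\partial V=\nu .
$$
In particular $d(\psi Y)/d(Y)=1+O(\varepsilon)$.

The function $V-\mathcal C(\nu1_Q)$ is holomorphic and bounded by $C$ inside $Q$, so it is $C$-Lipschitz on $B(0,5)$. Split $\nu1_Q=\nu'+\nu''$, where $\nu'=\nu1_{Q\cap2B}$. Then $|\mathcal C\nu'|\le Cr$ and $|\langle S\nu'\rangle_B|\le2$. On $B$, the function $\mathcal C\nu''$ is holomorphic with second derivative at most $4/r$, so its derivative $S\nu''$ oscillates by at most $8$.

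With $b=\langle S(\nu1_Q)\rangle_B$, it follows that
$$
V(z)-V(z')=b(z-z')+O(r)\qquad(z,z'\in B).
$$
Consequently
$$
\frac{d(\psi U)}{d(U)}=\big|1+\tfrac\varepsilon2b\big|+O(\varepsilon)+O(\varepsilon^2/r).
$$
Since $|b|\le10/r$, taking logarithms proves the lemma when $\varepsilon_0$ is small in terms of $r_0$. $\square$

Let $m$ be a nonatomic probability measure on a compact set $X$. For $x\in X$ and $0<u\le1$, call a compact set $U\subset X$ *admissible* if $x\in U$ and $m(U)\ge u$. Define
$$
D^\phi(x,u)=\sup_{U\text{ admissible}}m(U)\,\frac{d(\phi X)^2}{d(\phi U)^2}.
$$
Taking $U=X$ gives $D^\phi\ge1$. For fixed $u$, admissible sets have diameters bounded below, so $D^\phi(\cdot,u)$ is bounded.

The nonempty compact subsets of $X$ form a compact space in the Hausdorff metric. On this space diameter is continuous and $m$ is upper semicontinuous. Hence the supremum is attained, and $D^\phi(\cdot,u)$ is upper semicontinuous.

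**Proposition 7.** *There is an absolute constant $A\ge1$ such that, for every Borel function $u:X\to(0,1]$ with finitely many values,*
$$
\int\log D^{\mathrm{id}}(x,u(x))\,dm\le K\int\log D^\phi(x,u(x))\,dm+(K-1)\log A .
$$

*Proof.* Put $\varepsilon=n^{-1}\log K$. Write $\phi=\psi_n\circ\dots\circ\psi_1$ with each $\psi_k$ being $e^\varepsilon$-quasiconformal. Let $\phi_0=\mathrm{id}$, $\phi_k=\psi_k\circ\dots\circ\psi_1$, and
$$
\mathcal E_k=\int\log D^{\phi_k}(x,u(x))\,dm .
$$
All the maps $\phi_k$ are $K$-quasiconformal. By quasisymmetry there is $r_0>0$, independent of $k$ and $n$, such that $d(\phi_kU)\ge r_0\,d(\phi_kX)$ for all admissible $U$. Take $n$ so large that $\varepsilon<\min(1,\varepsilon_0)$.

Fix $k<n$. The quantities $D^{\phi_k}$ are unchanged by postcomposition with similarities. We may therefore assume that $Y=\phi_kX$ contains $0$ and has diameter $1$. Transport $m$ and $u$ to $Y$, and write $D(x)$ for the transported function $D^{\phi_k}(\cdot,u(\cdot))$. Thus $D(x)$ is the maximum of $m(U)/d(U)^2$ over admissible $U\subset Y$.

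Choose a maximizer $U_x$ of largest diameter $r(x)\in[r_0,1]$. The function $r$ is Borel. Indeed, for $c\le1$, the maximum $D_c$ taken under the extra constraint $d(U)\ge c$ is Borel by the compactness argument above, and $\{r\ge c\}=\{D_c=D\}$.

If $\rho\ge r(x)$, then $Y\cap B(x,\rho)$ contains $U_x$, so it is admissible. Hence
$$
m(B(x,\rho))\le4D(x)\rho^2\qquad(\rho\ge r(x)). \tag{6}
$$
Let $\frac\varepsilon2\nu$ be the coefficient of $\psi_{k+1}$. Use $U_x$ as a competitor at step $k+1$. By Lemma 6, the new value of $\log D(x)$ is at least
$$
\log D(x)-\varepsilon\operatorname{Re}\langle S(\nu1_Q)\rangle_{B(x,r(x))}-C\varepsilon .
$$
Integrate this bound. By (6), Lemma 5 applies with $\Theta=4D$, and gives
$$
\mathcal E_{k+1}\ge\mathcal E_k-\varepsilon(\mathcal E_k+a)
$$
with an absolute constant $a>0$. Therefore $\mathcal E_n+a\ge(1-\varepsilon)^n(\mathcal E_0+a)$. Let $n\to\infty$, so that $(1-\varepsilon)^n\to1/K$, and put $A=e^a$. $\square$

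## 4. Proof of Theorem 1

Every gauge $g$ satisfies $g(2r)\le4g(r)$. So the following standard facts hold for Borel sets $Z\subset\mathbb C$.

- **(H1)** If $H^g(Z)=\infty$, then $Z$ has compact subsets of finite, arbitrarily large $H^g$ measure [10].
- **(H2)** If $H^g(Z)<\infty$ and $b>1$, then for $H^g$-a.e. $z\in Z$ we have $H^g(Z\cap U)\le b\,g(d(U))$ for all sufficiently small compact $U\ni z$ [8, 2.10.18].
- **(H3)** Let $\sigma$ be a finite Borel measure. If, at each $z\in Z$, we have $\sigma(U)\le g(d(U))$ for all sufficiently small compact $U\ni z$, then $\sigma(Z)\le H^g(Z)$. This is the mass distribution principle.

**Proposition 8.** *Suppose that $d(X)=d(\phi X)=1$. Let $E_1,\dots,E_n\subset X$ be disjoint Borel sets, let $h_j$ be gauges, and put $g_j=(h_j)_K$. Assume that, for some $c>1$,*
$$
c\,H^{h_j}(F)\le H^{g_j}(\phi F)<\infty\qquad\text{for all }j\text{ and all Borel }F\subset E_j .
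$$
*Then $\sum_jH^{g_j}(\phi E_j)\le A$.*

*Proof.* By inner regularity we may assume that the $E_j$ are compact. Fix $1<b<c$ and define
$$
\sigma(F)=b^{-1}\sum_jH^{g_j}(\phi(F\cap E_j)),\qquad T=\sigma(X).
$$
It suffices to prove $T\le A$ and then let $b\to1$. Assume $T>0$, and form $D^{\mathrm{id}}$ and $D^\phi$ with the nonatomic probability measure $m=\sigma/T$.

For $\sigma$-a.e. $x\in E_j$ the following hold.

(i) There is $\delta(x)>0$ such that $\sigma(U')\le g_j(d(\phi U'))$ for all compact $U'\ni x$ with $d(\phi U')<\delta(x)$.

(ii) There are arbitrarily small compact sets $U\ni x$ with $\sigma(U)>h_j(d(U))$.

Statement (i) follows from (H2), since the sets $\phi E_j$ are at positive distance from one another. The set $F\subset E_j$ where (ii) fails is an $F_\sigma$ set, by continuity of $h_j$. By (H3) and the hypothesis, $\sigma(F)\le H^{h_j}(F)\le(b/c)\sigma(F)$. Hence $\sigma(F)=0$.

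Fix a point $x$ satisfying (i) and (ii). Take $U$ as in (ii); we may assume $U\subset X$. Put $r=d(U)>0$ and $\beta=h_j(r)/r^2$. By taking $U$ small we ensure that $\beta^{1/K}\ge T/\delta(x)^2$. Choose a rational $u$ with
$$
h_j(r)<Tu\le\sigma(U).
$$
Then $U$ is admissible, and $T\,D^{\mathrm{id}}(x,u)\ge\beta$.

We claim that $T\,D^\phi(x,u)\le\beta^{1/K}$. Let $U'$ be admissible and put $\rho=d(\phi U')$. If $\rho\ge\delta(x)$, then $\sigma(U')/\rho^2\le\beta^{1/K}$ by the choice of $U$. If $\rho<\delta(x)$, then, with $\varrho$ associated to $h_j$,
$$
g_j(\rho)\ge\sigma(U')>h_j(r)=g_j(\varrho(r)).
$$
So $\rho>\varrho(r)$, and (2) gives
$$
\frac{\sigma(U')}{\rho^2}\le\frac{g_j(\rho)}{\rho^2}\le\frac{g_j(\varrho(r))}{\varrho(r)^2}=\beta^{1/K}.
$$
This proves the claim.

Thus for $m$-a.e. $x$ there is a rational $u\in(0,1]$ with
$$
\log D^{\mathrm{id}}(x,u)-K\log D^\phi(x,u)\ge(K-1)\log T. \tag{7}
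$$
Enumerate the rationals in $(0,1]$. Let $u_l(x)$ be the first among the first $l$ of them that satisfies (7), and put $u_l(x)=1$ if there is none. The set where there is none has measure tending to $0$, and the left side of (7) is bounded for $u=1$. Apply Proposition 7 to $u_l$ and let $l\to\infty$. We obtain $T\le A$. $\square$

*Proof of Theorem 1.* For $\lambda>0$ the definition of $h_K$ gives $(\lambda h)_K(\rho)=\lambda h_K(\lambda^{-\kappa/2}\rho)$. Hence
$$
\lambda^{1/K}h_K\le(\lambda h)_K\le\lambda h_K\quad(\lambda\ge1),\qquad
(\lambda r^s)_K=\lambda^{1-1/p}r^t\quad(\lambda>0). \tag{8}
$$

Assume first that $H^{h_K}(\phi E)<\infty$. If $F\subset E$ is Borel and $H^h(F)=0$, apply Proposition 8 to $F$ and the gauge $\lambda h$. It gives $\lambda^{1/K}H^{h_K}(\phi F)\le A$ for all $\lambda\ge1$, so $H^{h_K}(\phi F)=0$. The Radon–Nikodym theorem now provides $J$.

Let $\chi=\sum_j\chi_j1_{E_j}$ be a simple function with disjoint $E_j\subset E$, with $\chi_j\ge1$, and with $c\chi\le J$ for some $c>1$. Put $h_j=\chi_j^{1/\kappa}h$. By (8), $(h_j)_K\ge\chi_j^{1/\kappa-1}h_K$, and the hypothesis of Proposition 8 holds. Therefore
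$$
\int\chi^{1/\kappa}\,dH^h=\sum_jH^{h_j}(E_j)\le A.
$$
Taking the supremum over $\chi$ proves the integral bound in (a). Hölder's inequality on $\{J>1\}$ then gives (3).

For (b), use the same argument with arbitrary $\chi_j>0$ and $h_j=\chi_j^pr^s$. In this case $(h_j)_K=\chi_j^{p-1}r^t$ by (8).

Finally, for general $E$, inequality (3) bounds uniformly the measures of all compact subsets of $\phi E$ of finite $H^{h_K}$ measure. By (H1), $H^{h_K}(\phi E)<\infty$. So the initial assumption always holds. $\square$

## 5. Proof of Theorem 2

We use iterated radial stretchings, as in [22]. Put $g=h_K$.

**Construction.** The only disk of generation $0$ is $B(0,1)$, and $\phi_0(z)=\varrho(1)z$. Suppose that $\phi_n$ is $K$-quasiconformal and maps each disk $D$ of generation $n$, of radius $r$ say, by a similarity onto a disk of radius $\varrho(r)$.

By Vitali's theorem, choose finitely many disjoint disks $\widehat D_j=B(z_j,R_jr)\subset D$ such that
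$$
d(\widehat D_j)\le\operatorname{dist}(\widehat D_j,\partial D),\qquad\sum_jR_j^2\ge1-2^{-n-2}. \tag{9}
$$
Since $h(R_jr)\ge R_j^2h(r)$, there is $0<r_j\le R_jr$ with $h(r_j)=R_j^2h(r)$. The disks $D_j=B(z_j,r_j)$ are the children of $D$.

To obtain $\phi_{n+1}$, precompose $\phi_n$ with the homeomorphism that is the identity outside the disks $\widehat D_j$, equals
$$
z_j+(z-z_j)\left(\frac{|z-z_j|}{R_jr}\right)^{1/K-1}\quad\text{on }\widehat D_j\setminus D_j,
$$
and is a similarity on each $D_j$. The changes occur where $\phi_n$ is a similarity, so $\phi_{n+1}$ is $K$-quasiconformal. The image of $D_j$ has radius
$$
\varrho(r)R_j\Big(\frac{r_j}{R_jr}\Big)^{1/K}=\varrho(r_j),
$$
which completes the induction.

Since $R_j\le1/3$, the maps $\phi_n$ converge uniformly to a $K$-quasiconformal map $\phi$. Let $E$ be the set of points that lie in a disk of every generation. In each generation the sum of the numbers $h(r)$ lies between $h(1)/2$ and $h(1)$. Hence $H^h(E)\le4h(1)$.

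**Lower bound.** Give the image of each disk of generation $n$ the mass $h(r)=g(\varrho(r))$, and take a weak limit $\sigma$ as $n\to\infty$. It is supported on $\phi E$ and has mass at least $h(1)/2$. If $\Delta=\phi D$ has radius $\rho$ and $\widehat\Delta_j=\phi\widehat D_j$, then
$$
\sigma(\widehat\Delta_j)\le g(\rho)\,|\widehat\Delta_j|/|\Delta|.
$$

Let $U\subset\phi E$ be compact, with diameter $\ell>0$. For any such $\Delta$, the disks $\widehat\Delta_j$ of radius at most $\ell$ that meet $U$ lie in a disk of radius $3\ell$. Their total mass is therefore at most
$$
g(\rho)\min(1,9\ell^2/\rho^2)\le9g(\ell). \tag{10}
$$

Now let $\Delta=\phi D$ be the image disk of latest generation that contains $U$. By comparing areas, at most nine of its disks $\widehat\Delta_j$ of radius greater than $\ell$ meet $U$. For each of these, $U\not\subset\phi D_j$. By (9), all the disks packed into $\phi D_j$ that meet $U$ have radius at most $\ell$. So (10), applied inside $\phi D_j$, gives $\sigma(U\cap\phi D_j)\le9g(\ell)$.

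In total, $\sigma(U)\le90g(\ell)$. Hence $H^g(\phi E)\ge h(1)/180$, which proves (a).

**Proof of (b).** For $h=r^s$ the map just constructed is the identity outside $B(0,1)$. Its density $J_0$ exists by Theorem 1 and scaling. By (a), $J_0\ge c_0>0$ on a set $E_0$ with $H^s(E_0)>0$.

Inside $X=B(0,1/2)$ take disjoint disks $B(z_j,R_j)$ converging to a point. In each, use the radial stretching that takes $B(z_j,r_j)$ onto $B(z_j,\rho_j)$, where $r_j<R_j$ and $\rho_j=R_j^\kappa r_j^{1/K}$. Inside $B(z_j,r_j)$ insert a rescaled copy of the example. The resulting map is $K$-quasiconformal and is the identity outside $X$.

On the $j$-th copy the density is multiplied by $\lambda_j=\rho_j^t/r_j^s$, and $\lambda_j^pr_j^s=R_j^2$. In particular $\lambda_j\to\infty$ as $r_j\to0$. Choose the $r_j$ so small that $\sum r_j^s<\infty$ and $\Phi(y)\ge R_j^{-2}y^p$ for $y\ge c_0\lambda_j$. Then the union of the copies has finite $H^s$ measure, and each copy contributes at least $c_0^pH^s(E_0)$ to $\int\Phi(J)\,dH^s$. $\square$

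## 6. Proof of Theorem 3

Constants may now depend on $s$ and $\Lambda$. The next lemma will show that, on a regular set, the remainder in (5) receives a definite contribution from every scale.

**Lemma 9.** *Given $0<s<2$ and $\Lambda,\Lambda'\ge1$, there is $\eta\in(0,1/2)$ with the following property. Let $E$ be $(s,\Lambda)$-regular, $x\in E$ and $0<r\le d(E)$. Put*
$$
W(x,r)=\{z:|z-x|<r,\ \operatorname{dist}(z,E)>\eta r\}.
$$
*Suppose that $q$ is holomorphic on $W(x,r)$, and that $G$ is measurable with $1/\Lambda'\le G(z)\operatorname{dist}(z,E)^{2-s}\le\Lambda'$ there. Then*
$$
\int_{W(x,r)}\frac{(|q|-G)^2}G\ge\eta r^s .
$$

*Proof.* By scaling take $x=0$ and $r=1$. Let $\mathbb D$ be the open unit disk. Suppose that there are counterexamples $E_n,q_n,G_n$ with $\eta_n\to0$.

Pass to a subsequence along which $\operatorname{dist}(\cdot,E_n)\to\operatorname{dist}(\cdot,Z)$ locally uniformly, for a closed set $Z\ni0$, and along which the regular measures on $E_n$ converge weakly. The limit measure is supported on $Z$ and gives mass $\approx\rho^s$ to $B(z,\rho)$, for $z\in Z$ and $\rho<1$. Since $0<s<2$, the set $Z$ has neither isolated points nor interior points.

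On each compact subset of $\mathbb D\setminus Z$, the functions $G_n$ are eventually uniformly bounded, and $|q_n|-G_n\to0$ in $L^2$. So a subsequence of $q_n$ converges locally uniformly to a holomorphic function $q$ with
$$
|q(z)|\approx\operatorname{dist}(z,Z)^{s-2}\qquad(z\in\mathbb D\setminus Z).
$$
Extend $1/q$ by zero on $Z\cap\mathbb D$. The extension is continuous on $\mathbb D$ and holomorphic off its zero set. By Radó's theorem [18, Theorem 12.14], it is holomorphic in $\mathbb D$. But its zero set $Z\cap\mathbb D$ is neither discrete nor all of $\mathbb D$, a contradiction. $\square$

### Proof of (a)

Normalize $d(E)=1$, and let $m$ be the regular measure on $E$. For each $0<\delta\le1/12$ there are nested finite Borel partitions $\mathcal P_n$, $n\ge0$, of $E$, with the following property [11, Theorem 2.2]: each $P\in\mathcal P_n$ has a center $z_P\in P$ such that
$$
E\cap B(z_P,\delta^n/4)\subset P\subset B_P:=B(z_P,2\delta^n).
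$$

**Step 1: a gain in the linear estimate.** Fix $P\in\mathcal P_n$, and rescale so that $B_P=B(0,2)$ and $m(P)\approx1$. Let $P_i$ be the children of $P$, and put
$$
B_i=B_{P_i},\qquad w_i=\frac{m(P_i)}{m(P)},\qquad f=\sum_iw_i\frac{1_{B_i}}{|B_i|}.
$$
Take $G$ from Lemma 4. The constants in this step do not depend on $\delta$.

Regularity gives $f\lesssim\delta^{s-2}$, and $\int_{B(z,\rho)}f\lesssim\rho^s$ for $\rho\ge\delta$. By (4),
$$
\int f\log G\le(2-s)\log(1/\delta)+C .
$$

Let $|z|\le1/20$, and suppose that $\ell=\operatorname{dist}(z,E)\ge4\delta$. Then $f$ vanishes in the interior of $B(z,\ell/2)$. So $Sf$ is holomorphic near $z$, and $Mf(z)\lesssim\ell^{s-2}$. If $y\in E$ is nearest to $z$, then $E\cap B(y,\ell)\subset P$, because $\ell\le1/20$. Hence
$$
\int_{B(z,3\ell)}f\ge \frac{m(B(y,\ell))}{m(P)}\gtrsim\ell^s .
$$
By (4), $G(z)\approx\ell^{s-2}$. This determines $\Lambda'$, and hence the number $\eta$ of Lemma 9.

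Consider the radii $r=\eta^k/40$, $k\ge0$, with $\eta r\ge4\delta$. For each one, choose a maximal $2r$-separated subset of $E\cap B(0,1/40)$. It has $\gtrsim r^{-s}$ points $x$. The regions $W(x,r)$ are disjoint for each fixed $r$. They are also disjoint for different $r$, since $\eta r<\operatorname{dist}(z,E)<r$ on $W(x,r)$.

By Lemma 9, each of these radii contributes at least a fixed positive amount to the remainder in (5). There are at least $\log(1/\delta)/\log(1/\eta)-C$ such radii. So there is $\gamma=\gamma(s,\Lambda)\in(0,(2-s)/3)$ with
$$
\int_Q|Sf|\le(2-s-3\gamma)\log(1/\delta)+C . \tag{11}
$$

**Step 2: nearly conformal maps.** Let $\psi$ be $e^\varepsilon$-quasiconformal, and put
$$
y_i=\log\frac{d(\psi B_i)}{\delta\,d(\psi B_P)}.
$$
Apply Lemma 6 with $U=B=B_i$ and $Y=B_P$. For $\varepsilon$ small in terms of $\delta$, it gives
$$
|y_i|\le C\varepsilon/\delta,\qquad\sum_iw_iy_i\le\frac\varepsilon2\Big(\int_Q|Sf|+C\Big).
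$$
By (11) we can fix $\delta=\delta(s,\Lambda)$ so small that the last expression is at most $\frac\varepsilon2(2-s-2\gamma)\log(1/\delta)$.

Define
$$
\alpha=\frac{s}{1-\frac\varepsilon2(2-s-\gamma)} .
$$
For small $\varepsilon$ we have $0<\alpha<2$. Since $e^y\le1+y+y^2$ for $|y|\le1$, there is $\varepsilon_1(s,\Lambda)>0$ such that, for $\varepsilon\le\varepsilon_1$,
$$
\log\sum_iw_ie^{\alpha y_i}\le\frac{\alpha\varepsilon}2(2-s-\gamma)\log\frac1\delta=(\alpha-s)\log\frac1\delta .
$$
Equivalently,
$$
\sum_im(P_i)\,d(\psi B_{P_i})^\alpha\le\delta^s\,m(P)\,d(\psi B_P)^\alpha .
$$
This inequality is scale invariant and holds for every $P$. Iterate it, and use $m(P)\gtrsim\delta^{ns}$ for $P\in\mathcal P_n$. We get
$$
\sup_n\sum_{P\in\mathcal P_n}d(\psi B_P)^\alpha<\infty,
$$
so $\dim_H\psi(E)\le\alpha$.

**Step 3: general maps.** Fix $\varepsilon<\min(\varepsilon_1,\log K)$ so small that
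$$
\frac1\alpha-\frac12=(1-\varepsilon)\Big(\frac1s-\frac12\Big)+\frac{\varepsilon\gamma}{2s}>e^{-\varepsilon}\Big(\frac1s-\frac12\Big).
$$
Factor $\phi=\phi'\circ\psi$, where $\psi$ is $e^\varepsilon$-quasiconformal and $\phi'$ is $Ke^{-\varepsilon}$-quasiconformal. Astala's bound for $\phi'$ gives $\dim_H\phi(E)\le t_0$, where
$$
\frac1{t_0}-\frac12=\frac{e^\varepsilon}K\Big(\frac1\alpha-\frac12\Big)>\frac1K\Big(\frac1s-\frac12\Big)=\frac1t-\frac12 .
$$
Thus $t_0<t$, and $t_0$ depends only on $s,K,\Lambda$. $\square$

### Proof of (b)

We may assume that $E$ is bounded. Put $\mu=H^s|_E$. By Theorem 1 and scaling, $H^t(\phi F)=\int_FJ\,d\mu$ for Borel $F\subset E$. Suppose that $\mu(\{J>0\})>0$. We shall find a subset $F'$ of $\{J>0\}$ that has positive measure and lies in a regular set. Then $H^t(\phi F')>0$, which contradicts (a). The construction follows an idea of Pajot, as used in [15]. Constants may now depend on the sets chosen.

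The upper density of $\mu$ is finite a.e., and the lower density is positive a.e. So there is a compact set $F\subset\{J>0\}$ with $\mu(F)>0$ and $d(F)\le1$ such that
$$
\mu(B(x,r))\approx r^s\qquad(x\in F,\ 0<r\le10).
$$
By the Lebesgue–Besicovitch density theorem, there is a compact $F'\subset F$ with $\mu(F')>0$ such that $\mu(F\cap B(x,r))\gtrsim r^s$ for $x\in F'$ and $0<r\le1$.

By the $5r$-covering lemma, choose disjoint disks $B_i=B(y_i,r_i)$, with $y_i\in F\setminus F'$ and $r_i=\operatorname{dist}(y_i,F')/10$, such that the disks $5B_i$ cover $F\setminus F'$. Let $Z_i\ni y_i$ be a similar copy, of diameter $r_i/2$, of one fixed $s$-regular self-similar Cantor set. Put
$$
Z=F'\cup\bigcup_iZ_i,\qquad m=\mu|_{F'}+\sum_iH^s|_{Z_i}.
$$
The set $Z$ is compact, since the $Z_i$ can accumulate only on $F'$. Also $m(Z_i)\approx r_i^s\approx\mu(B_i)\approx\mu(5B_i)$.

Let $x\in F'$. If $5B_i$ meets $B(x,r)$, then $10r_i\le|y_i-x|\le r+5r_i$, so $B_i\subset B(x,3r)$. Therefore
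$$
m(B(x,r))\lesssim\mu(B(x,3r)),\qquad m(B(x,3r))\gtrsim\mu(F\cap B(x,r)).
$$
This gives the regularity bounds at points of $F'$.

Let $x\in Z_i$. For $r\le r_i/2$ the bounds follow from those for $Z_i$, because $Z\cap B_i=Z_i$. For $r\ge22r_i$ they follow by comparison with disks centered at a nearest point of $F'$. For intermediate $r$ they follow by monotonicity. Thus $Z$ is $s$-regular and contains $F'$, as required. $\square$

## References

[1] A. Agazzi, K. Astala, R. Bañuelos, et al., *Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, arXiv:2609.28311.

[2] K. Astala, *Area distortion of quasiconformal mappings*, Acta Math. 173 (1994).

[3] K. Astala, A. Clop, J. Mateu, J. Orobitg, I. Uriarte-Tuero, *Distortion of Hausdorff measures and improved Painlevé removability for quasiregular mappings*, Duke Math. J. 141 (2008).

[4] K. Astala, A. Clop, X. Tolsa, I. Uriarte-Tuero, J. Verdera, *Quasiconformal distortion of Riesz capacities and Hausdorff measures in the plane*, Amer. J. Math. 135 (2013); arXiv:1002.1038.

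[5] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[6] A. Baernstein II, S. Montgomery-Smith, *Some conjectures about integral means of $\partial f$ and $\bar\partial f$*, in Complex Analysis and Differential Equations (Uppsala, 1997).

[7] A. Eremenko, D. Hamilton, *On the area distortion by quasiconformal mappings*, Proc. Amer. Math. Soc. 123 (1995).

[8] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[9] F. Gehring, E. Reich, *Area distortion under quasiconformal mappings*, Ann. Acad. Sci. Fenn. Ser. A I 388 (1966).

[10] J. Howroyd, *On dimension and on the existence of sets of finite positive Hausdorff measure*, Proc. London Math. Soc. 70 (1995).

[11] T. Hytönen, A. Kairema, *Systems of dyadic cubes in a doubling metric space*, Colloq. Math. 126 (2012).

[12] D. Kinderlehrer, G. Stampacchia, *An Introduction to Variational Inequalities and Their Applications*, Academic Press, 1980.

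[13] M. Lacey, E. Sawyer, I. Uriarte-Tuero, *Astala's conjecture on distortion of Hausdorff measures under quasiconformal maps in the plane*, Acta Math. 204 (2010).

[14] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[15] F. Nazarov, X. Tolsa, A. Volberg, *The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions*, Publ. Mat. 58 (2014).

[16] P. Nissinen, I. Prause, *On quasiconformal dimension distortion for subsets of the real line*, arXiv:2402.01291.

[17] Y. Ouyang, D. Spector, C. Stockdale, *A dimension-free weak-type (1,1) bound for the vector Riesz transform on $\mathbb R^n$*, arXiv:2608.18068.

[18] W. Rudin, *Real and Complex Analysis*, 3rd ed., McGraw-Hill, 1987.

[19] S. Smirnov, *Dimension of quasicircles*, Acta Math. 205 (2010).

[20] J. Tyson, *Quasiconformal and Sobolev distortion of dimension* (survey), arXiv:2603.11217.

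[21] X. Tolsa, *Quasiconformal distortion of Hausdorff measures*, arXiv:0907.4933.

[22] I. Uriarte-Tuero, *Sharp examples for planar quasiconformal distortion of Hausdorff measures and removability*, Int. Math. Res. Not. (2008); arXiv:0707.1184.
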